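\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\lc}{\mathsf{c}}
\newcommand{\lx}{\mathsf{x}}
\newcommand{\lm}{\mathsf{m}}
\newcommand{\lp}{\mathsf{p}}
\newcommand{\lqq}{\mathsf{q}}
\newcommand{\Rt}{\widetilde{R}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cusp}{cusp}

\begin{document}

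\title{Quasi-projectivity is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a smooth separated variety, given by affine charts and gluing maps, is quasi-projective. This holds for rational varieties over $\qq$ of any fixed, sufficiently large dimension. The main step produces a single smooth quasi-projective variety on which it is undecidable whether a subgroup of the Picard group contains an ample class. We encode the run of a register machine in the ray along which two convex cones touch. Both cones come from reflection groups, and the reflections are realized by isomorphisms between blow-ups of a toric variety. We also show that it is undecidable whether a smooth quasi-projective variety is quasi-affine, and whether a smooth separated algebraic space is a scheme.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%
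\section{Introduction}\label{sec:intro}

The symbols $\nn$ and $\nn_0$ stand for the positive and the nonnegative integers. A \emph{variety} is a separated, geometrically integral scheme of finite type over $\qq$. An algorithm receives a variety as a finite list of affine charts together with the maps that glue them.
\smallskip

A variety is \emph{quasi-projective} if it is isomorphic to a locally closed subscheme of a projective space, and \emph{quasi-affine} if it is isomorphic to a locally closed subscheme of an affine space. The first property says that some line bundle is ample, and the second says that the trivial line bundle is ample. The facts about ampleness that we need are listed in Section~\ref{sec:background}.
\smallskip

Nagata~\cite{Na58} and Hironaka~\cite{Hi62} constructed smooth complete varieties that are not projective, so there is a real problem of recognizing the quasi-projective varieties among all varieties. Kleiman~\cite{Kl66} proved Chevalley's conjecture that a smooth complete variety is projective when each of its finite subsets has an affine neighborhood. W{\l}odarczyk~\cite{Wl99} removed the completeness assumption in characteristic zero, and Benoist~\cite[Corollary 2]{Be13} extended the criterion to all normal varieties. These criteria do not supply a decision procedure. For toric varieties the problem is one of linear programming, and Berchtold and Hausen~\cite{BH07} give a polyhedral description of the ample cone for a large class of varieties with finitely generated Cox ring.
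\smallskip

Several other geometric problems are known to be undecidable. Kim and Roush~\cite{KR92} proved this for the existence of rational sections of a map to the plane, and Poonen~\cite{Po11} proved it for the existence of an automorphism moving a point into a subvariety; see the survey~\cite{Po14}. Yasuda~\cite{Ya21} studies decision problems for positivity of line bundles on projective schemes. On a projective variety the ampleness of a given line bundle is decidable, since one can search at the same time for a very ample power and for a subvariety violating the Nakai--Moishezon criterion. To our knowledge, it was not known whether quasi-projectivity is decidable, even with singularities allowed. We show that it is not.

\begin{theorem}[Undecidability of quasi-projectivity]\label{thm:main}
There is $n_0 \in \nn$ such that, for each $n \ge n_0$, no algorithm decides whether a given smooth rational variety of dimension $n$ is quasi-projective.
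\end{theorem}

Quasi-projectivity is unaffected by extension of the base field, so the same conclusion holds for the associated complex varieties. Most of the work goes into the following statement about one fixed variety.

\begin{theorem}[Ample classes in subgroups]\label{thm:ample}
There is a smooth rational quasi-projective variety $X$, with $\Pic X$ free of finite rank, such that no algorithm decides whether the subgroup of $\Pic X$ generated by a given finite set contains an ample class.
\end{theorem}

The proof adapts several known ideas. The simulation of a machine by a word that is read at one end and extended at the other comes from tag systems; see Minsky~\cite{Mi67} and De Mol~\cite{DM08}. Dube~\cite{Du93} obtained undecidable problems by intersecting a fractal set with a diagonal. Graphs of monotone maps appear as sets of isotropic lines in signature $(2,2)$ in the work of Mess~\cite{Me07}. Birational actions of Kac--Moody Weyl groups were constructed by Noumi and Yamada~\cite{NY00} and, through cluster mutations, by Inoue, Ishibashi, and Oya~\cite{IIO21}. Our maps are of the latter kind, and we view them as elementary transformations of blown-up toric varieties, as do Gross, Hacking, and Keel~\cite{GHK15}. Cantat and Oguiso~\cite{CO15} used universal Coxeter groups to compute cones of divisors. We prove the versions of these constructions that we use.
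\smallskip

Section~\ref{sec:background} covers ample classes, cones of reflection groups, and the undecidable problem from which we start. In Section~\ref{sec:upgrade}, we simulate that problem in a free group of integer matrices, convert the simulation into a question about two cones, and realize the cones on a variety. This proves Theorem~\ref{thm:ample}. Section~\ref{sec:gluing} deduces Theorem~\ref{thm:main} by a gluing construction. Section~\ref{sec:related} treats quasi-affine varieties and algebraic spaces and records two questions that remain open.

%%%%%%%%%%%%%%%%%%%%
\section{Background}\label{sec:background}

\subsection{Varieties and Ample Classes}

We write Picard groups additively and call their elements \emph{classes}. A class is \emph{effective} if it has a nonzero global section. For a section $s$ of a line bundle on a variety $Y$, let $Y_s$ be the open set where $s$ does not vanish. A class $L$ is \emph{ample} if $Y$ is covered by affine sets $Y_s$ with $s$ a section of a positive multiple of $L$. These sets then form a base of the topology. We use the following standard facts; see \cite[\S\S4.5, 4.6, 5.1, 5.3]{EGA2} and \cite[Corollaire 21.12.7]{EGA4}.

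\begin{enumerate}[label=(A\arabic*),ref=A\arabic*]
\item\label{A1} A variety is quasi-projective if and only if it has an ample class. It is quasi-affine if and only if the zero class is ample.
\item\label{A2} Ampleness is preserved by pullback along affine morphisms, by adding an ample or globally generated class, and by exterior products.
\item\label{A3} If $s$ is a section of $L$ and $Y_s$ is affine then, for every class $L'$ and all large $e$, the global sections of $eL + L'$ have no common zero on $Y_s$. If $L$ is ample then $eL + L'$ is ample and globally generated for all large $e$.
\item\label{A4} If $L$ is ample on $Y$ and $E$ is the exceptional divisor of a blow-up of $Y$ then $eL - E$ is ample on the blow-up for all large $e$.
\item\label{A5} Every nonempty affine open subset of a smooth variety $Y$ has the form $Y_s$.
\end{enumerate}

\subsection{Cones of Reflection Groups}

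Let $n \ge 3$. Call a symmetric $n \times n$ matrix $A$ \emph{admissible} if its diagonal entries are $2$ and its other entries are $-a_{ij}$, where every $a_{ij}$ is a positive even integer. Let $B$ be the bilinear form on $\rr^n$ with matrix $A$ in the standard basis $e_1, \ldots, e_n$. The reflection
\[
    s_i(d) := d - B(d, e_i)e_i
\]
preserves $B$, changes only the $i$th coordinate, and fixes the radical of $B$ pointwise. Let $W$ be the group generated by the $s_i$. We write $d \ge 0$ when all coordinates of $d$ are nonnegative, and we set
\[
    K(A) := \{d \in \rr^n : \gamma d \ge 0 \text{ for every } \gamma \in W\}.
\]
This closed convex cone is $W$-invariant. It is the dual of the Tits cone; compare the imaginary cone in~\cite[Chapter 5]{Ka90}.

\begin{lemma}\label{lem:cone}
The following statements hold for an admissible matrix $A$.
\begin{enumerate}[label=(\arabic*),ref=\arabic*]
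\item\label{cone1} $B(d, d) \le 0$ for every $d \in K(A)$.
\item\label{cone2} If $d \ge 0$ and $B(d, e_i) \ge 0$ then $d_i \ge \sum_{j \ne i} d_j$. The radical of $B$ contains no nonzero $d \ge 0$.
\item\label{cone3} Suppose that $d \ge 0$ and $B(d, e_j) \le 0$ for all $j$. Then $d \in K(A)$. Moreover, $B(s_{i_1} \cdots s_{i_k}d, e_{i_1}) \ge 0$ whenever $k \ge 1$ and consecutive indices are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{cone1}) Let $h \ge 0$ be the infimum of the coordinate sum on the orbit $Wd$. Given $\epsilon > 0$, choose $d' \in Wd$ with coordinate sum less than $h + \epsilon$. Applying $s_i$ lowers this sum by $B(d', e_i)$, so $B(d', e_i) < \epsilon$ for all $i$. Hence $B(d, d) = \sum_i d'_i B(d', e_i) \le \epsilon(h + \epsilon)$.

(\ref{cone2}) We have $2d_i \ge \sum_{j \ne i} a_{ij}d_j \ge 2\sum_{j \ne i} d_j$. If $d$ is in the radical then this holds for all $i$, and summing over $i$ gives $d = 0$ because $n \ge 3$.

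(\ref{cone3}) We prove by induction on $k$ both the stated inequality and $s_{i_1} \cdots s_{i_k}d \ge 0$. Put $d' := s_{i_2} \cdots s_{i_k}d \ge 0$. Then $B(d', e_{i_1}) \le 0$. For $k = 1$ this is the hypothesis, and for $k > 1$ it holds because $d'_{i_2} \ge d'_{i_1}$ by induction and~(\ref{cone2}). Thus, $s_{i_1}d' \ge 0$ and $B(s_{i_1}d', e_{i_1}) = -B(d', e_{i_1}) \ge 0$.
\end{proof}

\subsection{Register Machines and Residue Maps}

A \emph{register machine} has finitely many registers with values in $\nn_0$ and finitely many instructions. One instruction halts. Each of the others either increments a register, or tests a register for zero and decrements it if it is positive, and then names the next instruction according to the outcome. There is a register machine for which no algorithm decides which configurations lead to the halting instruction~\cite[Chapters 11 and 14]{Mi67}. We use the following arithmetic form of this fact, which goes back to Minsky and Conway~\cite{Co72}.

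\begin{lemma}\label{lem:residue}
There are $\mu \ge 2$, a set $\mathcal{H} \subseteq \{0, \ldots, \mu - 1\}$, and $\alpha_r, \beta_r \in \nn_0$ for $0 \le r < \mu$ with the following property. Define $g \colon \nn_0 \to \nn_0$ by $g(\mu k + r) := \alpha_r k + \beta_r$, and call $N \in \nn$ \emph{halting} if some term of $N, g(N), g^2(N), \ldots$ has its residue modulo $\mu$ in $\mathcal{H}$. Then no algorithm decides whether $N$ is halting.
\end{lemma}

\begin{proof}
Assign distinct primes to the registers and instructions of the machine above, and let $\mu$ be their product. Encode a configuration by the prime of its instruction times the primes of the registers raised to their values. The residue $r$ of the code determines the instruction and which registers are zero. So one step multiplies the code by a positive rational number $\varrho_r$ whose denominator divides both $\mu$ and $r$. Put $\varrho_r := 1$ if $r$ is not the residue of a configuration at which a step is taken. Let $\alpha_r := \varrho_r\mu$ and $\beta_r := \varrho_r r$, and let $\mathcal{H}$ consist of the residues divisible by the prime of the halting instruction.
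\end{proof}

The data of Lemma~\ref{lem:residue} remain fixed from now on.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Ample Class Problem}\label{sec:upgrade}

We construct two admissible matrices and, for each $N \in \nn$, a rational subspace that meets the product of their cones trivially if and only if $N$ is halting. We then translate this into a statement about ample classes.

\subsection{Transvections and Cusps}

For $z, z' \in \rr^2$, put $\langle z, z' \rangle := z_2z_1' - z_1z_2'$. The \emph{slope} of $z \ne 0$ is $[z] := z_1/z_2 \in \rr \cup \{\infty\}$. If $z_2, z_2' > 0$ then
\begin{equation}\label{eq:slope}
    \langle z, z' \rangle = z_2z_2'\,([z'] - [z]).
\end{equation}
For $v \in \zz^2$ and $\lambda \in \zz$, let $\tau_{v,\lambda} \in \mathrm{SL}_2(\zz)$ be the transvection $z \mapsto z - \lambda\langle z, v \rangle v$.

A \emph{cusp} is a triple $(v^-, v, v^+)$ of integer vectors with positive second coordinates such that
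\[
    \langle v^-, v \rangle = \langle v, v^+ \rangle = 1, \qquad v \equiv (0, 1) \ \text{ and } \ v^\pm \equiv (1, 0) \pmod 2.
\]
Its \emph{width} is $\kappa := \langle v^-, v^+ \rangle$, and we have $v^- + v^+ = \kappa v$. Its \emph{interval} is the closed real interval from $[v^-]$ to $[v^+]$. This interval contains $[v]$ and has length $\kappa/(v_2^-v_2^+)$.

Let $G$ be the free group on the nine letters $\lc_0, \ldots, \lc_4, \lx, \lm, \lp, \lqq$. A \emph{syllable} of a reduced word is a maximal subword that is a power of one letter. If $a$ is the $j$th letter, put $v(a) := (2j, 1)$ and $v^\pm(a) := (4j \pm 1, 2)$. These vectors form a cusp of width $4$ with interval $I_a := [2j - \frac12, 2j + \frac12]$. The nine intervals $I_a$ are pairwise disjoint. Let $G$ act on $\zz^2$, and hence on slopes, by $a \mapsto \tau_{v(a),8}$. This action is trivial modulo $2$.

In the coordinate $\zeta_a := 1/([z] - 2j)$, the letter $a$ acts by $\zeta_a \mapsto \zeta_a + 8$, and the complement of $I_a$ in $\rr \cup \{\infty\}$ is given by $|\zeta_a| < 2$. Thus, $a^e$ maps this complement onto
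\[
    J_{a,e} := \{|\zeta_a - 8e| < 2\},
\]
which is a proper subset of $I_a$ when $e \ne 0$.

Suppose that $\xi \in G$ maps the interval of a cusp to a set not containing $\infty$. Then the images under $\xi$ of the three vectors have second coordinates of the same sign. After multiplication by this sign they form a cusp of the same width, which we call the \emph{image} of the given cusp.

\begin{lemma}[Nested intervals]\label{lem:nested}
Let $a$ be a letter, and let $u$ be a reduced word with $s \ge 0$ syllables that does not end in $a^{\pm1}$.
\begin{enumerate}[label=(\arabic*),ref=\arabic*]
\item\label{nested1} If $ua$ begins with $b^{\pm1}$ then $uI_a \subseteq I_b$. The length of $uI_a$ is at most $4/(s + 1)$.
\item\label{nested2} If the reduced form of $\xi \in G$ begins with $ua^{\pm1}$ then $[\xi v(b)] \in uI_a$ for every letter $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u = a_1^{e_1} \cdots a_s^{e_s}$ in syllables. A nonzero power of a letter maps the intervals of all other letters into a proper subset of its own interval. This gives a chain of $s + 1$ intervals
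\[
    I_{a_1} \supsetneq a_1^{e_1}I_{a_2} \supsetneq \cdots \supsetneq uI_a.
\]
Each is the interval of a cusp of width $4$, so its length is $4$ divided by a positive integer. The lengths decrease strictly, which proves~(\ref{nested1}). For~(\ref{nested2}), note that a nonzero power of a letter maps $[v(b)]$ into its own interval, whether or not that letter is $b$. Now apply the syllables of $\xi$ from right to left.
\end{proof}

For $u$ and $a$ as in Lemma~\ref{lem:nested} and $k \in \nn$, let $\cusp(u, a, k)$ be the image under $u$ of the cusp
\[
    \bigl(v^-(a),\ v(a),\ a^{k-1}v^+(a)\bigr).
\]
Since $av^+(a) = v^+(a) + 8v(a)$, its width is $8k - 4$. Its interval is $uI_{a,k}$, where $I_{a,k} \subseteq I_a$ is the complement of $\{-2 < \zeta_a < 8k - 6\}$. If $v$ is its middle vector then $ua^eu^{-1}$ acts as $\tau_{v,8e}$.

\subsection{A Simulation in the Free Group}

Take $2\mu$ states: a \emph{live} state $r$ and an \emph{idle} state $\bar r$ for each $r \in \{0, \ldots, \mu - 1\}$. Let $G$ act on the states from the right as follows. The letter $\lx$ adds $1$ modulo $\mu$ to each live state and fixes the idle states. The letter $\lm$ exchanges $r$ and $\bar r$. All other letters act trivially. Put $\rho(r) := \lx^r$ and $\rho(\bar r) := \lx^r\lm$.

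We describe an orbit of a letter $a$ by a triple $(u, a, k)$, where $k$ is its size and $u$ is the shortest value of $\rho$ on it. We call these triples \emph{cycles}. They are
\[
    (1, \lx, \mu), \quad (\lx^r, \lm, 2), \quad (\lx^r, a, 1) \text{ for } a \notin \{\lx, \lm\}, \quad (\lx^r\lm, a, 1) \text{ for } a \ne \lm,
\]
where $0 \le r < \mu$.

The intervals of the corresponding cusps are pairwise disjoint. Indeed, the intervals $I_{\lm,2}$, $I_a$ for $a \notin \{\lx, \lm\}$, and $\lm I_a \subseteq J_{\lm,1}$ for $a \ne \lm$ are pairwise disjoint and avoid $I_{\lx}$. Their images under $\lx^r$ lie in $J_{\lx,r}$, and the sets $J_{\lx,0}, \ldots, J_{\lx,\mu-1}, I_{\lx,\mu}$ are pairwise disjoint. Number the cycles $(u_i, a_i, k_i)$, for $1 \le i \le \nu$, so that their intervals run from left to right. Put
\[
    t_i := u_ia_i^{k_i}u_i^{-1}.
\]

Consider the graph with an edge from $s$ to $s \cdot a$ for each state $s$ and letter $a$. In the $i$th cycle, the element $\rho(s)\,a\,\rho(s \cdot a)^{-1}$ equals $t_i$ for exactly one edge and is trivial for the others. Mark that edge with a symbol $T_i$. We \emph{read} a word $\eta$, not necessarily reduced, by following it from the state $0$ and recording $T_i$ or $T_i^{-1}$ whenever we cross the edge marked $T_i$ forwards or backwards. Let $\omega(\eta)$ be the recorded word. For a word $\omega$ in the symbols, let $\omega[t]$ be the result of substituting $t_i$ for each $T_i$. If the reading ends at the state $s$ then telescoping gives
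\begin{equation}\label{eq:telescope}
    \eta = \omega(\eta)[t]\,\rho(s) \quad \text{in } G.
\end{equation}

For $0 \le r < \mu$, define the following positive words, called \emph{productions}:
\begin{align*}
    P(\lc_0, r) &:= 1, & P(\lc_1, r) &:= \begin{cases} \lc_3\lc_0 & \text{if } r = \mu - 1, \\ 1 & \text{otherwise,} \end{cases} & P(\lc_2, r) &:= \lc_4\lc_0\lx^{\mu - r}, \\
    P(\lc_3, r) &:= (\lc_1\lc_0\lx)^{\alpha_r}, & P(\lc_4, r) &:= (\lc_1\lc_0\lx)^{\beta_r}\lc_2\lc_0.
\end{align*}
Here $1$ is the empty word. Call the index $i$ \emph{productive} if its cycle has the form $(\lx^r, \lc_l, 1)$, and \emph{final} if in addition $l = 2$ and $r \in \mathcal{H}$. For such a productive index, put $u_i' := \lp^iP(\lc_l, r)$ and $a_i' := \lm$. For every other index, put $u_i' := \lp^i$ and $a_i' := \lqq$. In both cases, define the word
\[
    t_i' := u_i'(a_i')^{-k_i}(u_i')^{-1}.
\]
The letters $\lp$ and $\lqq$ play no role in the computation. They serve to place certain intervals in a prescribed order.

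For $N = \mu k + r$ with $0 \le r < \mu$, put
\[
    C(N) := (\lc_1\lc_0\lx)^N\lc_2\lc_0 \qquad \text{and} \qquad C'(N) := (\lc_3\lc_0)^k\lc_4\lc_0\lx^{\mu - r}.
\]
Fix $N \in \nn$. Without performing any cancellation, define words by
\begin{equation}\label{eq:recursion}
    \eta_0 := C(N), \qquad \omega_j := \omega(\eta_j), \qquad \eta_{j+1} := C(N)\,\omega_j[t'].
\end{equation}
By induction, $\eta_j$ is a prefix of $\eta_{j+1}$ and $\omega_j$ is a prefix of $\omega_{j+1}$.

\begin{lemma}[The simulation]\label{lem:simulation}
The following statements hold.
\begin{enumerate}[label=(\arabic*),ref=\arabic*]
\item\label{sim1} No $\omega_j$ contains $T_i^{-1}$ with $i$ final. Some $\omega_j$ contains $T_i$ with $i$ final if and only if $N$ is halting.
\item\label{sim2} The reduced forms of $\eta_j$ and $\eta_{j+1}$ have a common prefix with at least $j$ syllables.
\end{enumerate}
\end{lemma}

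\begin{proof}
Following $C(N)$ from the state $0$ leads to the residue $r$ of $N$, and the productions met along the way spell $C'(N)$. Following $C'(N)$ from $r$ leads back to $0$, and the productions spell $C(g(N))$. Let $\theta_j$ be the concatenation of the first $j + 1$ terms of
\[
    C(N),\ C'(N),\ C(g(N)),\ C'(g(N)),\ C(g^2(N)),\ \ldots.
\]
It follows that $\theta_{j+1}$ is $C(N)$ followed by the productions met while reading $\theta_j$.

Let $\bar\eta_j$ be obtained from $\eta_j$ by deleting all occurrences of $\lp^{\pm1}$ and $\lqq^{\pm1}$. We show by induction that $\bar\eta_j$ is obtained from $\theta_j$ by inserting blocks $\lm^{-1}P^{-1}\lm^{-1}$, with $P$ a production. This is clear for $j = 0$, so assume it for $j$. The letters $\lp^{\pm1}$ and $\lqq^{\pm1}$ fix every state and record no productive symbol. An inserted block moves from a live state $r$ to $\bar r$, stays there along $P^{-1}$, and returns to $r$. It also records no productive symbol. Hence the productive symbols in $\omega_j$ are exactly those of $\omega(\theta_j)$, in the same order and all with exponent $1$. The other symbols contribute only $\lp^{\pm1}$ and $\lqq^{\pm1}$ to $\eta_{j+1}$. The letters $\lc_0, \ldots, \lc_4$ occur in $\theta_j$ in pairs $\lc_l\lc_0$ with $l \ge 1$. Such a pair, read at $r$, contributes $P\,\lm^{-1}P^{-1}\lm^{-1}$ to $\bar\eta_{j+1}$, where $P = P(\lc_l, r)$. This completes the induction. It also proves~(\ref{sim1}), because the states at which $\lc_2$ is read in the words $\theta_j$ are the residues of $N, g(N), \ldots$.

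The word $\bar\eta_j$ is reduced: the only negative letter that can be adjacent to a positive one is $\lm^{-1}$, and $\lm$ itself never occurs. If two letters cancel while $\eta_j$ is being reduced then the subword from one to the other is trivial in $G$, and it stays trivial after $\lp$ and $\lqq$ are deleted. So only letters $\lp^{\pm1}$ and $\lqq^{\pm1}$ cancel, and $\eta_j$ is reduced by treating its maximal subwords in these letters separately. The same is true of $\eta_{j+1}$. The two reduced forms therefore agree up to the last letter of $\bar\eta_j$. This common prefix contains $\theta_j$ as a subsequence, so it has at least $j$ syllables.
\end{proof}

\subsection{Two Cones in Signature $(2,2)$}

Write $C := C(N)$. For $1 \le i \le \nu$, put
\[
    (v_i^-, v_i, v_i^+) := \cusp(u_i, a_i, k_i) \qquad \text{and} \qquad (w_i^-, w_i, w_i^+) := \cusp(Cu_i', a_i', 1).
\]
The intervals of the first family run from left to right. Those of the second family are disjoint and run from right to left. Indeed, the $i$th one lies in $CJ_{\lp,i}$ by Lemma~\ref{lem:nested}(\ref{nested1}), the sets $J_{\lp,i} \subseteq I_{\lp}$ move to the left as $i$ grows, and $C$ is increasing on $I_{\lp}$ because $\infty \notin CI_{\lp}$.

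On $\rr^2 \otimes \rr^2$, consider the symmetric bilinear form
\[
    \Phi(z \otimes y, z' \otimes y') := \langle z, z' \rangle\langle y, y' \rangle.
\]
Its quadratic form is twice the determinant, so its isotropic vectors are the tensors of rank at most one. Define
\[
    h_i^\pm := v_i^\pm \otimes w_i + v_i \otimes w_i^\mp.
\]

\begin{lemma}[The first reflection group]\label{lem:gram}
The Gram matrix $A$ of the $2\nu$ vectors $h_i^\pm$ is admissible and does not depend on $N$. If $R_i^\pm$ is the $\Phi$-reflection in $h_i^\pm$ then $R_i^+R_i^- = t_i \otimes Ct_i'C^{-1}$.
\end{lemma}

\begin{proof}
The definition of a cusp gives $\Phi(h_i^\pm, h_i^\pm) = 2$ and $\Phi(h_i^+, h_i^-) = -2$. For $i < j$, the pairing of $h_i^\pm$ with $h_j^+$ or $h_j^-$ is a sum of four terms. By~\eqref{eq:slope} and the order of the intervals, each term is the product of a positive integer and a negative integer. All the $h_i^\pm$ are congruent modulo $2$, so all their pairings are even. Thus, $A$ is admissible. Changing $N$ transforms the second family of cusps by a single element of $\mathrm{SL}_2(\zz)$, and this does not change $A$.

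Now fix $i$ and drop it from the notation. The reflection $R^\pm$ fixes $v \otimes w$ and $v^\pm \otimes w^\mp$, and it exchanges $v^\pm \otimes w$ with $-v \otimes w^\mp$. Hence
\[
    R^\pm(z \otimes y) = f_\pm^{-1}(y) \otimes f_\pm(z), \qquad \text{where } f_\pm(v) = w \text{ and } f_\pm(v^\pm) = -w^\mp.
\]
So $R^+R^- = f_+^{-1}f_- \otimes f_+f_-^{-1}$, and the two factors fix $v$ and $w$, respectively. From $v^- + v^+ = (8k - 4)v$ and $w^- + w^+ = 4w$, we obtain
\[
    f_+^{-1}f_-(v^-) = -v^+ - 4v = v^- - 8kv, \qquad f_+f_-^{-1}(w^+) = -w^- - (8k - 4)w = w^+ - 8kw.
\]
The factors are therefore $\tau_{v,8k}$ and $\tau_{w,-8k}$, which are the actions of $t$ and $Ct'C^{-1}$.
\end{proof}

Let $B$, $s_i^\pm$, $W$, and $K := K(A)$ be the objects attached to $A$, and write $e_i^\pm$ for the basis vectors and $d_i^\pm$ for the coordinates of $\rr^{2\nu}$. Define a linear map $\pi \colon \rr^{2\nu} \to \rr^2 \otimes \rr^2$ by $\pi(e_i^\pm) := h_i^\pm$. It pulls $\Phi$ back to $B$ and satisfies $\pi s_i^\pm = R_i^\pm\pi$. Its kernel lies in the radical of $B$.

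The second cone lies on the other side of the quadric $\Phi = 0$. Let $A'$ be the admissible $3 \times 3$ matrix with all $a_{ij} = 2$, let $B'$ be its form, and put $K' := K(A')$. Put $y_1 := (1, 0)$, $y_2 := (0, 1)$, and $y_3 := (-1, -1)$. Define $\pi' \colon \rr^3 \to \rr^2 \otimes \rr^2$ by
\[
    \pi'(e_i) := -(y_j \otimes y_k + y_k \otimes y_j), \qquad \{i, j, k\} = \{1, 2, 3\}.
\]

\begin{lemma}[The second reflection group]\label{lem:round}
The map $\pi'$ is an isomorphism onto the symmetric tensors and pulls $\Phi$ back to $-B'$. The cone $\pi'(K')$ contains $z \otimes z$ for every $z \in \rr^2$.
\end{lemma}

\begin{proof}
The identity $z \otimes z = \frac12\sum_i \langle z, y_i \rangle^2\,\pi'(e_i)$ holds for $z = y_1, y_2, y_3$. Both sides are quadratic in $z$, so it holds for all $z$. Hence $\pi'$ maps onto the three-dimensional space of symmetric tensors, and each $z \otimes z$ has a nonnegative preimage. The assertion about $\Phi$ follows from $\langle y_1, y_2 \rangle = \langle y_2, y_3 \rangle = \langle y_3, y_1 \rangle = -1$. Under $\pi'$, the $i$th reflection becomes $f \otimes f$, where $f(y_j) = y_j$ and $f(y_k) = -y_k$. So the reflections preserve the set of tensors $z \otimes z$, and the preimages of these tensors lie in $K'$.
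\end{proof}

From $N$ we can compute the rational subspace
\[
    S_N := \{(d, d') \in \rr^{2\nu} \times \rr^3 : \pi(d) = \pi'(d'), \text{ and } d_i^+ = 0 \text{ for every final } i\}.
\]

\begin{prop}[The cones detect halting]\label{prop:touch}
We have $S_N \cap (K \times K') = \{0\}$ if and only if $N$ is halting.
\end{prop}

\begin{proof}
Fix an index $o$ that is not productive, and put $d^\circ := e_o^+ + e_o^-$. This vector satisfies the hypothesis of Lemma~\ref{lem:cone}(\ref{cone3}), so it lies in $K$. Also, $\pi(d^\circ) = 8k_o\,v_o \otimes w_o$. Let $\gamma_j \in W$ be obtained from $\omega_j$ by substituting $s_i^+s_i^-$ for each $T_i$. Let $d^{(j)}$ be the positive multiple of $\gamma_jd^\circ$ with coordinate sum $1$, and let $\bar d$ be a limit point of the sequence $(d^{(j)})$. Then $\bar d \in K \setminus \{0\}$.

\begin{claim}\label{claim:exists}
There is $\bar d' \in K'$ with $\pi(\bar d) = \pi'(\bar d')$.
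\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:exists}]
By Lemma~\ref{lem:gram}, the tensor $\pi(d^{(j)})$ is a multiple of $\omega_j[t]v_o \otimes C\omega_j[t']C^{-1}w_o$. By~\eqref{eq:telescope} and~\eqref{eq:recursion}, it is thus a multiple of
\[
    \eta_j\rho(s)^{-1}u_o\,v(a_o) \otimes \eta_{j+1}u_o'\,v(\lqq)
\]
for some state $s$. The words $\rho(s)^{-1}u_o$ and $u_o'$ have bounded length. By Lemma~\ref{lem:simulation}(\ref{sim2}), the two elements of $G$ in this tensor have reduced forms with a common prefix whose number of syllables tends to infinity. By Lemma~\ref{lem:nested}, the slopes $x_j$ and $x_j'$ of the two factors are bounded and $x_j - x_j' \to 0$. Write $\pi(d^{(j)}) = c_j\,(x_j, 1) \otimes (x_j', 1)$. The $(2,2)$ entry of every $h_i^\pm$ is positive, so the numbers $c_j$ are positive and bounded. Passing to a subsequence gives $\pi(\bar d) = z \otimes z$ for some $z \in \rr^2$, and Lemma~\ref{lem:round} applies.
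\end{proof}

\begin{claim}\label{claim:unique}
If $(d, d') \in K \times K'$ and $\pi(d) = \pi'(d')$ then $\pi(d) = c\,\pi(\bar d)$ for some $c \ge 0$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:unique}]
The number $\Phi(\pi(d), \pi(d))$ equals both $B(d, d)$ and $-B'(d', d')$, so it vanishes by Lemma~\ref{lem:cone}(\ref{cone1}). Thus, $\pi(d)$ is a symmetric tensor of rank at most one. The same argument applies to $\pi(\bar d)$ and to $\pi(d + \bar d)$. We have $\pi(\bar d) \ne 0$ by Lemma~\ref{lem:cone}(\ref{cone2}). Two nonproportional symmetric tensors of rank one have a sum of rank two, so $\pi(d) = c\,\pi(\bar d)$ for some $c \in \rr$. If $c < 0$ then $d - c\bar d$ is a nonzero nonnegative vector in the radical, contrary to Lemma~\ref{lem:cone}(\ref{cone2}).
\end{proof}

Suppose that $N$ is not halting. By Lemma~\ref{lem:simulation}(\ref{sim1}), no reflection $s_i^+$ with $i$ final is used in any $\gamma_j$. Hence $\bar d_i^+ = 0$ for these $i$, and $(\bar d, \bar d')$ is a nonzero point of $S_N \cap (K \times K')$.

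Suppose that $N$ is halting. For all large $j$, write $\omega_j = \omega'T_i\omega_j''$, where $T_i$ is the first final symbol. Neither $i$ nor $\omega'$ depends on $j$. Let $\gamma \in W$ be the element obtained from $\omega'$. Since $T_i^{-1}$ never occurs, the reduced form of $T_i\omega_j''$ begins with $T_i$. Substitution turns this reduced form into a product of reflections that begins with $s_i^+$ and has distinct consecutive factors. Lemma~\ref{lem:cone}(\ref{cone3}) gives $B(\gamma^{-1}d^{(j)}, e_i^+) \ge 0$, and so $B(\gamma^{-1}\bar d, e_i^+) \ge 0$.

Now take $(d, d') \in S_N \cap (K \times K')$. By Claim~\ref{claim:unique}, the vector $d - c\bar d$ is in the radical of $B$ for some $c \ge 0$. Therefore $B(\gamma^{-1}d, e_i^+) \ge 0$. The vector $\gamma^{-1}d$ is nonnegative, and its coordinate at $e_i^+$ is $d_i^+ = 0$ because $s_i^+$ is not used in $\gamma$. Lemma~\ref{lem:cone}(\ref{cone2}) forces $d = 0$. Then $d' = 0$ because $\pi'$ is injective.
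\end{proof}

\subsection{A Rational Variety for Each Cone}\label{sub:variety}

In this subsection, $A$ is an arbitrary admissible $n \times n$ matrix. Let $Z \subseteq (\pp^1)^n$ be the open set where at most one of the coordinates $x_1, \ldots, x_n$ lies in $\{0, \infty\}$. Its complement has codimension two. Each monomial
\[
    m_i := \prod_{j \ne i} x_j^{a_{ij}}
\]
defines a morphism $Z \to \pp^1$. For $\varepsilon \in \{2, -2\}^n$, let $X_\varepsilon$ be the blow-up of $Z$ along the $2n$ centers
\[
    F_i^0 := \{x_i = 0,\ m_i = \varepsilon_i\} \qquad \text{and} \qquad F_i^\infty := \{x_i = \infty,\ m_i = -\varepsilon_i\}.
\]
The centers are pairwise disjoint and have codimension two. After a monomial change of coordinates, each is a hypersurface $x^k = \pm2$ in a torus. So each is smooth, and irreducible over $\qq$ by Eisenstein's criterion. Thus, $X_\varepsilon$ is a smooth rational quasi-projective variety.

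Let $H_i$ be the pullback of $\mathcal{O}(1)$ by $x_i$. Let $D_i^0$ and $D_i^\infty$ be the strict transforms of $\{x_i = 0\}$ and $\{x_i = \infty\}$. The exceptional divisors have classes $H_i - D_i^0$ and $H_i - D_i^\infty$. Hence the $3n$ classes $H_i, D_i^0, D_i^\infty$ form a basis of $\Pic X_\varepsilon$. We use these bases to identify the Picard groups for different $\varepsilon$.

\begin{lemma}[Reflections as isomorphisms]\label{lem:iso}
Let $\varepsilon'$ be obtained from $\varepsilon$ by changing the sign of $\varepsilon_i$. There is an isomorphism $\sigma_i \colon X_\varepsilon \to X_{\varepsilon'}$ such that
\[
    \sigma_i^*H_i = -H_i + \sum_{j \ne i} a_{ij}H_j + D_i^0 + D_i^\infty
\]
and $\sigma_i^*$ fixes all the other basis classes.
\end{lemma}

\begin{proof}
The rational function $x_i' := x_i(m_i + \varepsilon_i)/(m_i - \varepsilon_i)$ is given by a pencil of class $H_i + \sum_{j \ne i} a_{ij}H_j$ on $Z$, with base scheme $F_i^0 \sqcup F_i^\infty$. The blow-up of these two centers is therefore the hypersurface $Z(\varepsilon_i) \subseteq Z \times \pp^1$ defined by
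\[
    x_i'(m_i - \varepsilon_i) = x_i(m_i + \varepsilon_i),
\]
homogenized in each of $x_i$, $x_i'$, and $m_i$. Exchanging $x_i$ and $x_i'$ turns this equation into the one for $-\varepsilon_i$.

Suppose that $x_j \in \{0, \infty\}$ at a point of $Z(\varepsilon_i)$, for some $j \ne i$. Since $a_{ij} > 0$, we have $m_i \in \{0, \infty\}$ there, and so $x_i' = \pm x_i \notin \{0, \infty\}$. The exchange thus preserves the condition defining $Z$, and it is an isomorphism $Z(\varepsilon_i) \to Z(-\varepsilon_i)$. On the divisors $\{x_j = 0\}$ and $\{x_j = \infty\}$ it acts by $x_i \mapsto \pm x_i$. This preserves $m_j$ because $a_{ji}$ is even. So the remaining centers correspond to one another, and the exchange lifts to an isomorphism $\sigma_i$.

This isomorphism preserves the coordinates $x_j$ for $j \ne i$, and it matches the generic points of the divisors $D_j^0$ and $D_j^\infty$ for all $j$. Finally, $\sigma_i^*H_i$ is the class of the pencil minus the two exceptional divisors, which gives the stated formula.
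\end{proof}

For a class $L$, let $\ell_i(L)$ be the coefficient of $H_i$. For $d \in \rr^n$, put $L \cdot d := \sum_i \ell_i(L)d_i$. Let $\delta_i(L)$ be the degree of $L$ on a general line on which only $x_i$ varies. This is the sum of the coefficients of $H_i$, $D_i^0$, and $D_i^\infty$, and it is nonnegative when $L$ is effective. By Lemma~\ref{lem:iso}, the map $\sigma_i^*$ is an involution and
\begin{equation}\label{eq:action}
    (\sigma_i^*L) \cdot d = L \cdot s_i(d), \qquad \delta_i(\sigma_i^*L) = \delta_i(L), \qquad \delta_j(\sigma_i^*L) = \delta_j(L) + a_{ij}\ell_i(L) \ \text{ for } j \ne i.
\end{equation}
Put $X(A) := X_{(2, \ldots, 2)}$.

\begin{prop}[Effective and ample classes]\label{prop:classes}
Let $L \in \Pic X(A)$.
\begin{enumerate}[label=(\arabic*),ref=\arabic*]
\item\label{class1} If $L$ is effective then $L \cdot d \ge 0$ for all $d \in K(A)$.
\item\label{class2} If $L \cdot d > 0$ for all nonzero $d \in K(A)$ then there are an ample class $L'$ and $e \in \nn$ such that $L' \cdot d = eL \cdot d$ for all $d \in \rr^n$.
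\end{enumerate}
\end{prop}

\begin{proof}
(\ref{class1}) Every class $L'$ obtained from $L$ by applying maps $\sigma_i^*$ is effective on some $X_\varepsilon$. So we can choose such an $L'$ for which $\sum_j \delta_j(L') \in \nn_0$ is least. By~\eqref{eq:action}, minimality gives $\ell_i(L') \ge 0$ for all $i$. Hence $L' \cdot d \ge 0$ on $K(A)$. The same holds for $L$, by~\eqref{eq:action} and the invariance of $K(A)$.

(\ref{class2}) Let $Q$ be the convex cone generated by the linear forms $d \mapsto L' \cdot d$ with $L'$ ample on $X(A)$. For $\ell \in \nn^n$ and large $e$, the class $e\sum_i \ell_iH_i + \sum_i (D_i^0 + D_i^\infty)$ is ample on every $X_\varepsilon$, by~(\ref{A4}) and~(\ref{A2}). Pulling it back by compositions of the $\sigma_i$, we see that $Q$ contains the form $d \mapsto \sum_i \ell_i(\gamma d)_i$ for every $\gamma \in W$. So the dual cone of $Q$ lies in $K(A)$, and the closure of $Q$ contains the dual cone of $K(A)$. By hypothesis, the form of $L$ is interior to the latter cone. An interior point of the closure of a convex set belongs to that set, so this form lies in $Q$. It is nonzero because $(1, \ldots, 1) \in K(A)$ by Lemma~\ref{lem:cone}(\ref{cone3}). Being rational, it is a positive rational combination of finitely many forms of ample classes. Clearing denominators finishes the proof.
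\end{proof}

\subsection{Completion of the Ample Class Problem}

Return to the matrices $A$ and $A'$ of Lemmas~\ref{lem:gram} and~\ref{lem:round}. For the rest of the paper, put
\[
    X := X(A) \times X(A').
\]
This variety does not depend on $N$. It is obtained from an open subset of $(\pp^1)^{2\nu+3}$ with complement of codimension two by blowing up smooth irreducible centers, so $\Pic X = \Pic X(A) \oplus \Pic X(A')$. The pairing $L \cdot d$ extends additively to $d \in \rr^{2\nu+3}$. Proposition~\ref{prop:classes} holds for $X$ with the cone $K \times K'$: restrict a section to general slices for~(\ref{class1}), and take exterior products for~(\ref{class2}). Let $H$ be the sum of all $2\nu + 3$ classes $H_i$, so that $H \cdot d$ is the coordinate sum of $d$. Define
\[
    V_N := \{L \in \Pic X : L \cdot d = 0 \text{ for all } d \in S_N\}.
\]

\begin{prop}\label{prop:criterion}
The following conditions are equivalent.
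\begin{enumerate}[label=(\arabic*),ref=\arabic*]
\item\label{crit1} The number $N$ is halting.
\item\label{crit2} The group $V_N$ contains an ample class.
\item\label{crit3} There is $L \in \Pic X$ such that $L - H$ is effective and $L \cdot d \le 0$ for all $d \in S_N$ with $d \ge 0$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume~(\ref{crit1}). By Proposition~\ref{prop:touch}, the subspace $S_N$ misses the compact convex set of points of $K \times K'$ with coordinate sum $1$. So some linear form vanishes on $S_N$ and is positive on this set. Since $S_N$ is rational, the form can be taken to have integer coefficients. Proposition~\ref{prop:classes}(\ref{class2}) now gives~(\ref{crit2}).

A large multiple of an ample class in $V_N$ satisfies~(\ref{crit3}), by~(\ref{A3}).

Assume~(\ref{crit3}), and let $d \in S_N \cap (K \times K')$. Proposition~\ref{prop:classes}(\ref{class1}) gives $H \cdot d \le L \cdot d \le 0$, so $d = 0$. Thus, $N$ is halting by Proposition~\ref{prop:touch}.
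\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ample}]
A basis of $V_N$ can be computed from $N$. By Proposition~\ref{prop:criterion}, an algorithm as in the statement would decide whether $N$ is halting, contrary to Lemma~\ref{lem:residue}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From Ample Classes to Quasi-Projectivity}\label{sec:gluing}

We attach finitely many charts to a vector bundle over $X$. Each new chart imposes linear inequalities on any ample class of the resulting scheme $Y_N$. The conditions coming from any two charts are compatible, and this makes $Y_N$ separated. All of them together are compatible exactly when $N$ is halting. The construction uses the multihomogeneous spectra of Brenner and Schr\"oer~\cite{BS03}, and the use of pairwise overlapping cones follows~\cite{BH07}.

Choose divisors representing a basis of $\Pic X$, and form the graded domain
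\[
    R := \bigoplus_{L \in \Pic X} H^0(X, L).
\]
For homogeneous $a \ne 0$, we have $R_a = \bigoplus_L H^0(X_a, L)$. Call $a$ \emph{small} if $X_a$ is affine and every line bundle of $X$ is trivial on it. Then $R_a$ is a Laurent polynomial ring over $\mathcal{O}(X_a)$. If $L$ is ample then $X$ is covered by finitely many sets $X_a$, with the $a$ small sections of one positive multiple of $L$. Fix one such family $\mathcal{S}$, of ample degree $L_0$.

A \emph{ruling} consists of a nonzero homogeneous $b \in R$ and an isomorphism $X_b \cong \pp^1 \times U$, with $U$ an affine open subset of an affine space, such that the degree on the fibers $\pp^1$ is a surjection $\Pic X \to \zz$. Since $\Pic(\pp^1 \times U) = \zz$, the ring $R_b$ is then a Laurent polynomial ring over $\mathcal{O}(U)[\xi_0, \xi_1]$, where $\xi_0, \xi_1$ are homogeneous coordinates on $\pp^1$. A homogeneous element of fiber degree $e$ is a form of degree $e$ in $\xi_0, \xi_1$.

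Each coordinate $x_i$ of either factor of $X$ gives a ruling with fiber degree $\delta_i$. It is defined on the open set where $m_i \ne \pm2$ and no other coordinate of either factor is $0$ or $\infty$. Such rulings exist for every choice of signs $\varepsilon$. Pulling them back by $\sigma_i$ gives rulings of $X$ with fiber degrees $\delta_j + a_{ij}\ell_i$, by~\eqref{eq:action}. We can therefore fix rulings $b_1, \ldots, b_k$, with fiber degrees $c_1, \ldots, c_k$, such that every $\ell_i$ is a rational linear combination of the $c_j$. Each $c_j$ is nonnegative on effective classes and positive on ample classes.

Now fix $N$. Compute integer generators $d_1, \ldots, d_s$ of the extreme rays of the cone $\{d \in S_N : d \ge 0\}$, where $s = 0$ is allowed. Choose positive rational numbers $\lambda_{lj}^\pm$ such that
\[
    L \cdot d_l = \sum_{j=1}^k (\lambda_{lj}^+ - \lambda_{lj}^-)\,c_j(L) \qquad \text{for all } L \in \Pic X.
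\]
Put $M := \Pic X \oplus \zz^k$, and define cones in $M \otimes \rr$ by
\begin{align*}
    \Gamma_j &:= \{(L, t) : c_j(L) \le t_j\} \quad \text{for } 1 \le j \le k, \\
    \Gamma_{k+1} &:= \Bigl\{(L, t) : \sum_j \lambda_{lj}^+t_j \le \sum_j \lambda_{lj}^-c_j(L) \text{ for } 1 \le l \le s\Bigr\}.
\end{align*}
The definitions give the following two properties.
\begin{enumerate}[label=(C\arabic*),ref=C\arabic*]
\item\label{C1} If $(L, t)$ lies in all the $\Gamma_j$ then $L \cdot d_l \le 0$ for all $l$.
\item\label{C2} If $L \cdot d_l < 0$ for all $l$, and each $t_j$ is slightly larger than $c_j(L)$, then $(L, t)$ is interior to all the $\Gamma_j$.
\end{enumerate}
Taking $L = -H$ in~(\ref{C2}) shows that the cones have a common rational interior point.

Let $\Rt$ be the $M$-graded polynomial ring over $R$ with the following blocks of variables. Block $0$ has $k$ variables, whose degrees are the standard basis of $\zz^k$. For $1 \le j \le k + 1$, block $j$ has finitely many variables, whose degrees generate $\Gamma_j$ as a cone and $M$ as a group. This is possible because a cone with nonempty interior contains a basis of $M$. Let $z^{(j)}$ be the product of the variables in block $j$.

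Call a nonzero homogeneous $f \in \Rt$ \emph{full} if $\Rt_f$ has a homogeneous unit of every degree in $M$. Then $\Rt_f$ is a Laurent polynomial ring over its degree zero part $\Rt_{(f)}$. Put $D(f) := \Spec \Rt_{(f)}$. For homogeneous $f' \ne 0$, the scheme $D(ff')$ is a principal open subset of $D(f)$. So the schemes $D(f)$ glue to an integral scheme. On it, each $\chi \in M$ defines a line bundle $\mathcal{O}(\chi)$ whose sections over $D(f)$ are the elements of degree $\chi$ in $\Rt_f$. A full element $f$ is a global section of $\mathcal{O}(\deg f)$ with nonvanishing locus $D(f)$.

Let $Y_N$ be the union of the charts $D(f)$ for the following full elements:
\[
    az^{(0)} \ \ (a \in \mathcal{S}), \qquad b_jz^{(j)} \ \ (1 \le j \le k), \qquad az^{(k+1)} \ \ (a \in \mathcal{S}).
\]
The \emph{type} of a chart is the number of the block that it uses. The union $Y^0$ of the charts of type $0$ is a vector bundle over $X$, whose fiber coordinates come from the variables outside block $0$. For every small $a$, whether or not it belongs to $\mathcal{S}$, the set $D(az^{(0)})$ is the preimage of $X_a$ in $Y^0$.

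We say that a chart $D(f)$ \emph{attains} $\chi \in M \otimes \qq$ if a positive multiple of $\chi$ is the degree of a product of positive powers of all the factors of $f$, namely the variables in its block and the factor $a$ or $b_j$. Such a product defines the same chart. A chart of type $j \ge 1$ attains every rational interior point $\chi$ of $\Gamma_j$, because $\chi - \epsilon\deg f \in \Gamma_j$ for small rational $\epsilon > 0$. The chart $D(az^{(0)})$ attains $(\deg a, t)$ for every $t \in \qq_{>0}^k$.

\begin{lemma}\label{lem:variety}
The scheme $Y_N$ is a smooth rational variety. It can be computed from $N$, and its dimension can be bounded independently of $N$.
\end{lemma}

\begin{proof}
For each chart, $\Rt_f$ is a localization of a polynomial ring over $R_a$ or $R_{b_j}$ at one element. So it is smooth and of finite type over $\qq$, and hence so is $\Rt_{(f)}$. The dense open subset $Y^0$ is rational and geometrically integral, and thus so is $Y_N$.

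Any two charts attain a common vector. For two charts of positive type, take a common interior point of the cones. For a chart of type $0$ and one of type $j \le k$, take $(L_0, t)$ with all coordinates of $t$ large. For types $0$ and $k + 1$, take $(L_0, t)$ with all coordinates of $t$ small and positive. So any two charts can be written as $D(f)$ and $D(f')$ with $\deg f = \deg f'$. Then $\Rt_{(ff')}$ is generated by $\Rt_{(f)}$ and the element $f/f' \in \Rt_{(f')}$. This proves that $Y_N$ is separated.

The finitely many rings $R_a$ and $R_{b_j}$, and the maps between their localizations, are finite data that do not depend on $N$. The degrees of the variables can be computed from $N$, and hence so can the charts and the gluing maps. An extreme ray of $\{d \in S_N : d \ge 0\}$ is determined by its support, so $s \le 2^{2\nu+3}$. Each $\Gamma_j$ is thus defined by a bounded number of inequalities in a fixed space, and a bounded number of variables suffices.
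\end{proof}

For $0 \le j \le k + 1$, choose a rational point $p_j$ in a chart of type $j$ at which all variables outside block $j$ vanish. For $1 \le j \le k$, require also that $\xi_0, \xi_1 \in R_{b_j}$ vanish at $p_j$. Such points exist because these equations define, in $\Spec \Rt_f$, the product of a torus with $X_a$ or with the base of the ruling. The points are distinct, since $z^{(j)}$ vanishes at $p_i$ exactly when $i \ne j$.

\begin{prop}\label{prop:gluing}
The following conditions are equivalent.
\begin{enumerate}[label=(\arabic*),ref=\arabic*]
\item\label{glue1} The number $N$ is halting.
\item\label{glue2} The variety $Y_N$ is quasi-projective.
\item\label{glue3} There is $\mathcal{L} \in \Pic Y_N$ such that, for every $\mathcal{L}' \in \Pic Y_N$ and all large $e$, none of the points $p_j$ is a common zero of the global sections of $e\mathcal{L} + \mathcal{L}'$.
\end{enumerate}
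\end{prop}

\begin{proof}
Assume~(\ref{glue1}). By Proposition~\ref{prop:criterion}, the group $V_N$ contains an ample class. Subtracting $H$ from a large multiple of it gives an ample class $L$ with $L \cdot d_l < 0$ for all $l$. By~(\ref{C2}), some $\chi = (L, t)$ with $t \in \qq_{>0}^k$ is interior to all the $\Gamma_j$. Cover $Y^0$ by finitely many sets $D(az^{(0)})$, with $a$ a small section of a positive multiple of $L$. These sets and the charts of positive type all attain $\chi$. So $Y_N$ is covered by affine nonvanishing loci of sections of $\mathcal{O}(e\chi)$ for one suitable $e \in \nn$. This line bundle is ample, which proves~(\ref{glue2}).

Condition~(\ref{glue2}) implies~(\ref{glue3}) by~(\ref{A1}) and~(\ref{A3}).

Before assuming~(\ref{glue3}), we determine the line bundles on $Y_N$ and their sections. The complement of $Y^0$ is the union of the zero locus of $z^{(0)}$ and the common zero locus of $\mathcal{S}$. The latter meets only charts of type $1, \ldots, k$, where it lies in $\{\xi_0 = \xi_1 = 0\}$, so it has codimension at least two. Each variable $z$ of block $0$ is a prime element of $\Rt$, so it cuts out a prime divisor of class $\mathcal{O}(\deg z)$. Since $\Pic Y^0 = \Pic X$, every line bundle on $Y_N$ has the form $\mathcal{O}(\chi)$. A global section of $\mathcal{O}(\chi)$ lies in $\Rt[1/z^{(0)}]$, because the sets $X_a$ with $a \in \mathcal{S}$ cover $X$. It is also regular on the chart of type $1$, so no variable of block $0$ occurs in it with a negative exponent. Thus, it is an element of degree $\chi$ in $\Rt$.

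Suppose that a homogeneous $F \in \Rt$ does not vanish at $p_j$. Then some term of $F$ does not vanish there. That term is a nonzero homogeneous $\varphi \in R$ times a monomial in block $j$. If $1 \le j \le k$ then $c_j(\deg\varphi) = 0$, since $\xi_0$ and $\xi_1$ vanish at $p_j$. If $j = k + 1$ then $c_i(\deg\varphi) \ge 0$ for all $i$. In both cases $(\deg\varphi, 0) \in \Gamma_j$, and so $\deg F \in \Gamma_j$. If $j = 0$ then the component of $\deg F$ in $\Pic X$ is $\deg\varphi$, which is effective.

Now assume~(\ref{glue3}), and write $\mathcal{L} = \mathcal{O}(L, t)$. Taking $\mathcal{L}' = 0$ and using $p_1, \ldots, p_{k+1}$, we find that $(L, t)$ lies in all the $\Gamma_j$. By~(\ref{C1}), we have $L \cdot d \le 0$ for all $d \in S_N$ with $d \ge 0$. Taking $\mathcal{L}' = \mathcal{O}(-H, 0)$ and using $p_0$, we find that $eL - H$ is effective for large $e$. So $N$ is halting by Proposition~\ref{prop:criterion}.
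\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n_0$ bound the dimensions of the varieties $Y_N$, as in Lemma~\ref{lem:variety}, and let $n \ge n_0$. From $N$ we can compute the smooth rational variety $Y_N \times \mathbb{A}^{n - \dim Y_N}$. It is quasi-projective if and only if $Y_N$ is. By Proposition~\ref{prop:gluing}, this happens if and only if $N$ is halting, which no algorithm decides.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quasi-Affineness and Related Questions}\label{sec:related}

The same constructions settle other recognition problems.

\subsection{Quasi-Affine Varieties}

\begin{theorem}\label{thm:quasi-affine}
For each sufficiently large $n$, no algorithm decides whether a given smooth rational quasi-projective variety of dimension $n$ is quasi-affine.
\end{theorem}

\begin{proof}
Let $X_N$ be the relative spectrum over $X$ of $\bigoplus_{L \in V_N} \mathcal{O}_X(L)$. It is a Zariski locally trivial bundle over $X$ whose fiber is a split torus. So it is a smooth rational quasi-projective variety of bounded dimension, and it can be computed from $N$.

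If $N$ is halting then $V_N$ contains an ample class. Its pullback to $X_N$ is trivial, and it is ample by~(\ref{A2}). Thus, $X_N$ is quasi-affine. Conversely, suppose that $X_N$ is quasi-affine. Then the pullback of $-H$ has a nonzero section, by~(\ref{A1}) and~(\ref{A3}). Its space of sections is $\bigoplus_{L \in V_N} H^0(X, L - H)$, so $N$ is halting by Proposition~\ref{prop:criterion}. A product with an affine space adjusts the dimension.
\end{proof}

In particular, the ampleness of a single line bundle, which is decidable on projective varieties, is undecidable on smooth quasi-projective varieties. This is so even for the trivial bundle. The varieties $X_N$ are never affine, since their quotient $X$ by a torus contains complete curves. Our method therefore leaves the following question open.

\begin{question}
Is there an algorithm that decides whether a smooth quasi-projective variety is affine?
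\end{question}

\subsection{Affine Neighborhoods and Algebraic Spaces}

The quotient of a smooth variety by a free action of a finite group is a smooth separated algebraic space. In the next statement, such a space is given by the variety and the action.

\begin{corollary}\label{cor:spaces}
No algorithm solves either of the following problems.
\begin{enumerate}[label=(\arabic*),ref=\arabic*]
\item\label{space1} Decide whether a given finite set of rational points on a given smooth variety has an affine open neighborhood.
\item\label{space2} Decide whether a given smooth separated algebraic space of finite type over $\qq$ is a scheme.
\end{enumerate}
\end{corollary}

\begin{proof}
(\ref{space1}) If $N$ is halting then $Y_N$ is quasi-projective, so $\{p_0, \ldots, p_{k+1}\}$ has an affine neighborhood. Conversely, such a neighborhood gives condition~(\ref{glue3}) of Proposition~\ref{prop:gluing}, by~(\ref{A5}) and~(\ref{A3}).

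(\ref{space2}) Consider the variety of tuples in $Y_N^{k+2}$ with distinct entries, and take its quotient by the symmetric group. If $N$ is halting then this variety is quasi-projective, so the quotient is a scheme.

Conversely, suppose that the quotient is a scheme. The preimage of a suitable affine open set is an affine open subset $O$ of $Y_N^{k+2}$ containing all permutations of $(p_0, \ldots, p_{k+1})$. Since $Y_N$ is rational, it has a dense open subset isomorphic to an open subset of an affine space. The $(k+2)$-fold product of this subset has trivial Picard group, and every prime divisor in its complement comes from one factor. So every line bundle on $Y_N^{k+2}$ is an exterior product. By~(\ref{A5}), the set $O$ is the nonvanishing locus of a section of some $\mathcal{L}_0 \boxtimes \cdots \boxtimes \mathcal{L}_{k+1}$. By~(\ref{A3}), for every $\mathcal{L}'$ and all large $e$, the sections of $(e\mathcal{L}_0 + \mathcal{L}') \boxtimes e\mathcal{L}_1 \boxtimes \cdots \boxtimes e\mathcal{L}_{k+1}$ have no common zero on $O$. Restrict them to the copy of the first factor through a permuted tuple beginning with $p_j$. This shows that $\mathcal{L}_0$ satisfies condition~(\ref{glue3}) of Proposition~\ref{prop:gluing}, so $N$ is halting.
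\end{proof}

The varieties $Y_N$ are not complete, because the zero section $X \subseteq Y^0$ is closed in $Y_N$. Lemma~\ref{lem:iso} also relies on the removal of the toric strata of codimension at least two. So the complete case is not settled here.

\begin{question}
Is there an algorithm that decides whether a smooth complete variety is projective?
\end{question}

\end{document}
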